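\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\BB}{\mathcal B}
\renewcommand{\P}{\mathbb P}
\DeclareMathOperator{\conv}{conv}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corr}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}

\title{\bf An exponential bound for triangulations of point sets in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that any set of $n$ points in $\R^d$ has at most $C_d^N$ triangulations with $N$ simplices, where $C_d$ depends only on $d$. In the plane, this is the theorem of Ajtai, Chv\'atal, Newborn and Szemer\'edi. For $d\geq 3$, it removes a factor $n!$ from the bound that follows from the work of Adiprasito and Benedetti. The main step is to show that a given abstract complex has only exponentially many realizations on a given point set. As an application, on any point set, almost no perfect matching extends to a triangulation with $o(n\log n)$ simplices.
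\end{abstract}

\section*{Introduction}

\paragraph{Triangulations of planar point sets.}
A \emph{triangulation} of a finite set $P\subset\R^d$ is a geometric simplicial complex with vertex set $P$ whose union is $\conv(P)$. We always assume that $P$ affinely spans $\R^d$. In 1982, Ajtai, Chv\'atal, Newborn and Szemer\'edi~\cite{ACNS} proved that $n$ points in the plane have at most $C^n$ triangulations, for an absolute constant $C$. This is the result for which they introduced the crossing lemma. Other proofs were later found by deleting and reinserting vertices~\cite{DeSo,Sei}, and the constant has been lowered many times, see e.g.~\cite{SaSe,ShSh}.

\paragraph{Higher dimensions.}
For $d\geq3$, the \emph{size} of a triangulation, i.e.\ its number $N$ of $d$-simplices, is no longer determined by $P$. It may be linear in $n$, or of order $n^{\lceil d/2\rceil}$. The classical bounds of Dey~\cite{Dey} and Dey and Shah~\cite{DeSh} on the total number of triangulations have $n^{\lceil d/2\rceil}$ in the exponent (see also~\cite[Section 8.4]{DRS}), and say little about small triangulations. Yet these are the ones most often met. Every set in general position in $\R^3$ has a triangulation of linear size~\cite{EPW}, and the Delaunay triangulation of uniform random points in a ball has linear expected size~\cite{Dw}. The natural extension of the planar theorem is therefore a bound which is exponential in $N$.

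\paragraph{Combinatorial types.}
Such a bound is known if triangulations are only counted up to isomorphism of abstract complexes. Building on work of Benedetti and Ziegler~\cite{BZ}, Adiprasito and Benedetti proved the following.

\begin{prop}[{\cite[Section 2]{AB}}]\label{prop_types}
The geometric triangulations of size $N$ of convex $d$-dimensional polytopes have at most $2^{d^2(d+1)!\,N}$ combinatorial types.
\end{prop}

By labelling the vertices, it follows that $P$ has at most $n!\,2^{O(N)}$ triangulations of size $N$. This is exponential in $N$ when $N\geq n\log n$, but for triangulations of linear size it only gives $n^{n+o(n)}$. To our knowledge, no bound of the form $n^{o(n)}$ valid for all point sets was available in that range, for any $d\geq3$. The planar methods do not carry over: generic segments in space never cross, and the hole left by a deleted vertex may have no triangulation~\cite{Sch}. Our main result removes the factor $n!$ in all dimensions.

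\begin{thm}\label{thm_main}
For every $d\geq2$, there is a constant $C_d$ such that every finite set $P\subset\R^d$ has at most $C_d^N$ triangulations of size $N$, for all $N\geq 1$.
\end{thm}

In other words, once the positions of the vertices are known, a simplicial mesh of their convex hull can be stored with a bounded number of bits per simplex. No assumption of general position is made. If triangulations are allowed to omit points of $P$, the bound is multiplied by at most $2^n$. The exponential order cannot be improved, since an iterated pyramid over a convex polygon has a Catalan number of triangulations, all of size $n-d$.

\paragraph{Realizations of a fixed complex.}
A \emph{realization} of an abstract simplicial complex $K$ on $P$ is a bijection from the vertices of $K$ to $P$ which maps $K$ isomorphically onto a triangulation of $P$. Theorem~\ref{thm_main} follows from Proposition~\ref{prop_types} and the next result, whose proof takes up most of the paper.

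\begin{thm}\label{thm_real}
For every $d\geq2$, there is a constant $C_d$ such that a complex with $N$ facets has at most $C_d^N$ realizations on any finite set $P\subset\R^d$.
\end{thm}

\paragraph{Applications.}
We first extend Theorem~\ref{thm_main} to subdivisions into convex polytopes. A \emph{flag} of such a subdivision is a chain of faces of dimensions $0,1,\dots,d$.

\begin{corr}\label{cor_subdiv}
There are $2^{O(N)}$ polytopal subdivisions of $\conv(P)$ with vertex set $P$ and at most $N$ flags.
\end{corr}

We also obtain lower bounds on the size of triangulations with prescribed features. They hold for all point sets, and the bound $n!\,2^{O(N)}$ is too weak to give either of them.

\begin{corr}\label{cor_lower}
There is $c=c(d)>0$ such that the following holds for $n$ large enough and for all sets $P,Q$ of $n$ points in $\R^d$. Call a triangulation \emph{small} if its size is at most $cn\log n$.
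\begin{enumerate}
\item If $n$ is even, a uniform perfect matching of $P$ is contained in a small triangulation of $P$ with probability at most $n^{-n/4}$.
\item A uniform bijection from $P$ to $Q$ maps some small triangulation of $P$ onto a triangulation of $Q$ with probability at most $n^{-n/2}$.
\end{enumerate}
\end{corr}

\paragraph{Sketch of proof.}
We encode a realization with $O(N)$ bits by revealing the positions of denser and denser sets of simplices. This is in the spirit of the random sampling of Clarkson and Shor~\cite{CS} and of the planar encoding of Denny and Sohler~\cite{DeSo}, but we never build coarser triangulations.

From each point $p\in P$ we draw a fixed curve, called a \emph{probe}. If the probe soon meets a simplex whose position is already known, then the decoder can recognize this simplex. To identify the vertex placed at $p$, it only needs directions from there in the dual graph, which has bounded degree. When a random proportion $1/k$ of the simplices is known, these directions take about $k$ bits. Doubling the proportion thus costs $O(N)$ bits. We may start from $k=\log N$, so this leads to $O(N\log\log N)$ bits in total.

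The difficulty is to make the costs of the successive doublings summable. Consider the simplices met by a probe, and the probes starting from their vertices. If these new probes go separate ways, then one of the simplices is likely to be unusually cheap to locate, and it can serve as a relay. If they run together, then we record a shortcut in the dual graph and share its cost among them. Section~\ref{sec_short} builds the shortcuts, and Section~\ref{sec_proof} finds the relays.

\section{Preliminaries}\label{sec_prelim}

\subsection{Basic definitions}

We fix $d\geq2$ and write $r=d+1$. Logarithms are in base $2$, and implied constants depend only on $d$. Until the end of the proof of Theorem~\ref{thm_real}, we fix $P$ and a complex $K$ which has a realization on $P$. We denote by $\F$ the set of its $N$ facets, and note that $|P|\leq rN$.

\paragraph{Graphs on the facets.}
All our graphs have vertex set $\F$, and each facet counts as adjacent to itself. For a graph $H$, we write $B_H(\sigma,\rho)$ for the ball of radius $\rho$ around $\sigma$, and $H^\rho$ for the graph joining the facets at $H$-distance at most $\rho$. We set $\Delta(H)=\max_\sigma|B_H(\sigma,1)|$, so that $\Delta(H^\rho)\leq\Delta(H)^\rho$. The \emph{$H$-diameter} of a set is the largest $H$-distance between two of its elements, where paths may leave the set.

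The \emph{dual graph} $G$ joins two facets when they share a face of dimension $d-1$. It satisfies $\Delta(G)\leq r+1\leq 2^r$. For a subset of $\F$, the word \emph{connected} always refers to $G$.

A \emph{corner} is a pair $u=(\sigma,v)$, where $v$ is a vertex of the facet $\sigma$. We call $[u]=\sigma$ its \emph{base}, and write $[X]$ for the set of bases of a set $X$ of corners.

\paragraph{Descriptions.}
We will encode each realization $f$ by a binary word, read from left to right by a decoder who knows $P$ and $K$. Each part of the word either has a length known in advance or finishes with an end symbol. If $x\geq1$ is known, then a subset of size at most $x$ of a known set of size $M$ can be described with
\begin{equation}\label{eqn_subset}
O\big(x\log(2+M/x)\big)
\end{equation}
bits. We say that $S\subset\F$ is \emph{located} once the decoder knows $S$ and the values of $f$ on all the vertices of the facets of $S$.

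\subsection{Probes and windows}

Remove from $\conv(P)$ all the hyperplanes spanned by points of $P$, and call the connected components of what remains the \emph{chambers}. Two chambers are adjacent if their closures share a piece of dimension $d-1$. An open convex set stays connected when finitely many flats of codimension $2$ are removed. Hence the adjacency graph of the chambers is connected, and so is its restriction to the chambers whose closure contains a given point.

In any triangulation of $P$, each chamber lies in exactly one $d$-simplex, and adjacent chambers lie in equal or adjacent simplices. In particular, the facets of $K$ containing a given vertex form a connected set.

For each $p\in P$, we fix a walk on the chambers which starts from a chamber whose closure contains $p$ and visits all the chambers. We call it the \emph{probe} of $p$. It depends only on $P$, so the decoder knows it.

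Now let $f$ be a realization and let $u=(\sigma,v)$ be a corner. Through $f$, the probe of $f(v)$ traces a walk in $G$ which visits all the facets and starts from a facet $\sigma'$ containing $v$. We precede this walk with a path from $\sigma$ to $\sigma'$ made of facets containing $v$, and we list the facets in order of first appearance. For $1\leq t\leq N$, the \emph{window} $\gamma_u[t]$ is the set of the first $t$ facets in this list. It is a connected set of size $t$ which contains $[u]$, so
\[ \gamma_u[t]\subset B_G([u],t). \]
For a graph $H$, we denote by $\gamma_u[H]$ the largest window of $u$ which is contained in $B_H([u],1)$. The windows depend on $f$ and are not known to the decoder.

\subsection{Locating facets}

The next lemma contains the only remaining use of geometry.

\begin{lem}\label{lem_locate}
Let $H$ be a graph known to the decoder, with $\Delta(H)\leq2^\lambda$ and $\lambda\geq1$. Let $S,S'\subset\F$ with $|S|\leq x$, where $x\geq1$ is known. Assume that $\gamma_u[H]$ meets $S'$ for every corner $u$ based in $S$. If $S'$ is located, then $S$ can be located with
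\[ O\big(x(\lambda+\log(2+N/x))\big) \]
further bits.
\end{lem}

\begin{proof}
Let $Q$ be the set of points $f(v)$, where $v$ is a vertex of a facet of $S$ but of no facet of $S'$. We first describe $S$ and $Q$ using~\eqref{eqn_subset}.

Let $p=f(v)\in Q$. We choose a corner $u=(\sigma,v)$ with $\sigma\in S$, and a facet $\tau\in\gamma_u[H]\cap S'$. Since $\tau$ does not contain $v$, it enters the list of $u$ when the probe of $p$ first meets it. Since $|\gamma_u[H]|\leq2^\lambda$, it is one of the first $2^\lambda$ facets of $S'$ met by this probe. The decoder knows the positions of the facets of $S'$, so it can list them in the order in which the probe meets them.

Therefore, we can specify $\tau$ with $O(\lambda)$ bits, then its $H$-neighbour $\sigma$ with $O(\lambda)$ bits, and finally the vertex $v$ of $\sigma$ with $O(1)$ bits. Doing so for the at most $rx$ points of $Q$ locates $S$.
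\end{proof}

\section{Shortcuts in the dual graph}\label{sec_short}

In this section, the realization $f$ is fixed.

\subsection{Scales, traps and weights}

\paragraph{Scales.}
Let $A\geq4r$ be a power of $2$. We set $m_0=1$ and $b_0=r$, and for $i\geq1$:
\[ t_i=2^{A^i},\qquad m_i=t_i^{5/4},\qquad b_i=3rt_i,\qquad \eps_i=A^{-2i},\qquad T_i=\frac{\eps_i\,t_i^{1/4}}{112\,(r+1)^i\,r^{i+2}}. \]
We take $A$ large enough, depending only on $d$, so that for all $i\geq1$:
\begin{gather}
100\,t_i^{3/4}\log\big(2^{b_{i-1}}+rt_i^{5/4}\big)\leq t_i,\label{eqn_P1}\\
\eps_it_i\geq8\qquad\mbox{and}\qquad T_i\,(\eps_i/32)^{r^{i+1}}\geq\ln(4r).\label{eqn_P2}
\end{gather}
This is possible. Indeed, we have $b_{i-1}\leq3rt_i^{1/A}$, and the logarithm of $T_i(\eps_i/32)^{r^{i+1}}$ is at least $A^i/4-O(ir^i\log A)$, where the implied constant does not depend on $A$. From now on $A$ is fixed. Apart from $i=0$, we only consider levels $i$ with $t_i\leq N$.

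\paragraph{Traps.}
For $W\subset\F$, let $\Phi_t(W)$ be the set of facets having a corner $u$ with $\gamma_u[t]\subset W$. If the facets outside $W$ are located, these are the facets that windows of length $t$ do not allow us to locate. We set
\[ \Psi_0(W)=W\qquad\mbox{and}\qquad\Psi_i(W)=\Psi_{i-1}\big(\Phi_{t_i}(W)\big), \]
and think of $\Psi_i(W)$ as the set of facets trapped in $W$ at level $i$. The map $\Psi_i$ is increasing and satisfies $\Psi_i(W)\subset W$. For $i\geq1$, since $t_1+\dots+t_i\leq2t_i$, it is also local:
\begin{equation}\label{eqn_local}
\sigma\in\Psi_i(W)\quad\Longrightarrow\quad\sigma\in\Psi_i\big(W\cap B_G(\sigma,2t_i)\big).
\end{equation}

An \emph{escape} of level $i$ from $\sigma$ is a sequence of sets $\CC_0=\{\sigma\},\CC_1,\dots,\CC_i$ with $|\CC_j|\leq r^j$, such that $\gamma_u[t_j]$ meets $\CC_j$ for every $1\leq j\leq i$ and every corner $u$ based in $\CC_{j-1}$. Unfolding the definition of $\Psi_i$ gives
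\begin{equation}\label{eqn_escape}
\sigma\notin\Psi_i(W)\quad\Longleftrightarrow\quad\mbox{some escape of level $i$ from $\sigma$ satisfies }\CC_i\cap W=\emptyset.
\end{equation}

\paragraph{Weights.}
We define weights $\mu_i\geq1$ on the facets by $\mu_0=1$ and
\[ \mu_i(\sigma)=1+\frac1{t_i}\sum_{u\,:\,\sigma\in\gamma_u[t_i]}\mu_{i-1}([u]). \]
The weight of a corner is that of its base, and the weight of a set is the sum of the weights of its elements. We have $\mu_i(\F)=N+r\mu_{i-1}(\F)$, so $\mu_i(\F)$ does not depend on $f$, and
\begin{equation}\label{eqn_total}
N\leq\mu_i(\F)\leq(r+1)^iN.
\end{equation}

The goal of this section is the following result. Its point is that $b_i$ is much smaller than $m_i$. Within a connected set trapped in a set of weight $m_i$, any facet can be specified from any other with only $b_i$ bits.

\begin{prop}\label{prop_short}
There are graphs $H_0=G,H_1,H_2,\dots$ such that:
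\begin{enumerate}
\item[(a)] $\Delta(H_i)\leq2^{b_i}$, and $H_i\supset G^{2t_i}$ for $i\geq1$;
\item[(b)] if $\mu_i(W)\leq m_i$, then every connected subset of $\Psi_i(W)$ is a clique of $H_i$;
\item[(c)] the whole sequence of graphs can be described with $O(N)$ bits.
\end{enumerate}
\end{prop}

We will use (b) in the following form.

\begin{lem}\label{lem_mass}
Assume that (a) and (b) hold at level $i$, and write $H=H_i$. Let $\Gamma\subset\Psi_i(W)$ be connected, with $H$-diameter at least $3$. Then for every $\sigma\in\Gamma$, we have
\[ \mu_i\big(W\cap B_H(\sigma,3)\big)>m_i. \]
\end{lem}

\begin{proof}
There is a $G$-path in $\Gamma$ which starts from $\sigma$ and leaves $B_H(\sigma,1)$. We stop it at its first facet outside this ball. Since $G\subset H$, the stopped path lies in $B_H(\sigma,2)$. By~\eqref{eqn_local} and (a), it is contained in $\Psi_i(W\cap B_H(\sigma,3))$; for $i=0$ this is immediate. It is not a clique of $H$, so the claim follows from (b).
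\end{proof}

\subsection{Cohesive sets of corners}\label{subsec_cohesive}

We fix $i\geq1$ and write $t=t_i$ and $\mu=\mu_{i-1}$. For $W\subset\F$, let $X(W)$ be the set of corners $u$ with $\gamma_u[t]\subset W$, so that $[X(W)]=\Phi_t(W)$. A set $X$ of corners is \emph{cohesive} if every $u\in X$ satisfies
\begin{equation}\label{eqn_cohesive}
\sum_{u'\in X}\mu(u')\,\big|\gamma_u[t]\cap\gamma_{u'}[t]\big|\geq t^{3/2}.
\end{equation}

\begin{lem}\label{lem_cohesive}
Let $W\subset\F$ with $\mu_i(W)\leq t^{5/4}$.
\begin{enumerate}
\item In a family of pairwise disjoint cohesive sets, at most $t^{3/4}$ members meet $X(W)$.
\item Every $X\subset X(W)$ has a cohesive (possibly empty) subset $X^*$ with $\mu(X\setminus X^*)\leq2t^{3/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
By the definition of $\mu_i$, summing over all the corners gives
\[ \sum_{u'}\mu(u')\,\big|W\cap\gamma_{u'}[t]\big|\leq t\mu_i(W)\leq t^{9/4}. \]
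By~\eqref{eqn_cohesive}, a cohesive set which meets $X(W)$ contributes at least $t^{3/2}$ to the left-hand side. This proves the first point.

For the second, we remove corners from $X$ one at a time, each time choosing one for which~\eqref{eqn_cohesive} fails in the current set, until this set is cohesive. Let $R$ be the set of removed corners, and let
\[ \Sigma=\sum_{u,u'\in R}\mu(u)\mu(u')\,\big|\gamma_u[t]\cap\gamma_{u'}[t]\big|. \]
By grouping the pairs according to the corner removed first, we get $\Sigma\leq2t^{3/2}\mu(R)$. On the other hand, all these windows lie in $W$, and $|W|\leq\mu_i(W)\leq t^{5/4}$. Hence, by the Cauchy--Schwarz inequality,
\[ \Sigma=\sum_{\sigma\in W}\Big(\sum_{u\in R\,:\,\sigma\in\gamma_u[t]}\mu(u)\Big)^2\geq\frac{\big(t\mu(R)\big)^2}{|W|}\geq t^{3/4}\mu(R)^2. \]
It follows that $\mu(R)\leq2t^{3/4}$.
\end{proof}

\subsection{Construction of the shortcuts}

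\begin{proof}[Proof of Proposition~\ref{prop_short}]
Properties (a) and (b) are clear for $i=0$. Let $i\geq1$ and assume that they hold at level $i-1$. We keep the notation of Section~\ref{subsec_cohesive}, and also write $H=H_{i-1}$, $m=m_{i-1}$ and $b=b_{i-1}$.

We create \emph{hubs} one after another. A hub $h$ consists of a nonempty cohesive set $X_h$ of corners and a subset $Y_h\subset X_h$, whose elements are called its \emph{witnesses}. We maintain the following properties:
\begin{itemize}
\item the sets $X_h$ are pairwise disjoint;
\item $|Y_h|\leq t^{5/4}$, and every facet of $[X_h]$ is within $H$-distance $6$ of $[Y_h]$.
\end{itemize}
At any time, let $J$ be the graph obtained from $H$ by turning $[Y_h]$ into a clique for each existing hub $h$. A pair $(\Gamma,W)$ is \emph{bad} if $\mu_i(W)\leq t^{5/4}$ and $\Gamma$ is a connected subset of $\Psi_i(W)$ with $J$-diameter larger than $100\,t^{3/4}$. As long as there is a bad pair, we use it to create a new hub as follows.

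\paragraph{Step 1: covering $\Gamma$.}
Call an existing hub $h$ \emph{active} if $X_h$ meets $X(W)$. By Lemma~\ref{lem_cohesive}, there are at most $t^{3/4}$ active hubs. For each of them, let $Z_h$ be the set of facets within $H$-distance $9$ of $[Y_h]$. Let $Y$ be a maximal set of facets of $\Gamma$ which belong to none of these sets $Z_h$ and are at pairwise $H$-distances at least $7$. Then $\Gamma$ is covered by the sets $Z_h$ and the balls $B_H(\sigma,6)$ for $\sigma\in Y$. We call \emph{pieces} those of these sets which meet $\Gamma$.

There are at most $|Y|+t^{3/4}$ pieces, each of $J$-diameter at most $19$. Join two pieces when they contain equal or $G$-adjacent facets. Since $\Gamma$ is connected, the resulting graph on the pieces is connected, so the $J$-diameter of $\Gamma$ is at most $20(|Y|+t^{3/4})$. As the pair is bad, we obtain
\begin{equation}\label{eqn_Ylarge}
|Y|>4t^{3/4}.
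\end{equation}
In particular, there are at most $2|Y|$ pieces. By going around a spanning tree of the graph on the pieces, we find a $J$-walk of length $O(|Y|)$ which visits all the facets of $Y$.

\paragraph{Step 2: the new hub.}
For $\sigma\in Y$, let $X_\sigma$ be the set of corners of $X(W)$ based in $B_H(\sigma,3)$. These sets are pairwise disjoint. They are also disjoint from every existing $X_h$, since otherwise $h$ would be active and $\sigma$ would lie in $Z_h$.

We have $\Gamma\subset\Psi_{i-1}(\Phi_t(W))$, and the $H$-diameter of $\Gamma$ is at least its $J$-diameter. Therefore, Lemma~\ref{lem_mass} at level $i-1$ gives
\[ \mu(X_\sigma)\geq\mu\big(\Phi_t(W)\cap B_H(\sigma,3)\big)>m. \]
By Lemma~\ref{lem_cohesive}, by~\eqref{eqn_Ylarge} and since $m\geq1$, the union of the sets $X_\sigma$ contains a cohesive set $X^*$ with
\begin{equation}\label{eqn_charge}
\mu(X^*)\geq m|Y|-2t^{3/4}\geq\tfrac12m|Y|.
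\end{equation}
The new hub $h$ has $X_h=X^*$, and $Y_h$ consists of one corner from each nonempty set $X^*\cap X_\sigma$. Since $|Y|\leq|W|\leq t^{5/4}$, both required properties are preserved.

\paragraph{Step 3: the graph $H_i$.}
The sets $X_h$ are nonempty and disjoint, so the process stops. For the final graph $J$, we set
\[ H_i=J^{100\,t^{3/4}}\cup G^{2t}. \]
There is no bad pair left, which proves (b). Each corner is a witness of at most one hub, so $\Delta(J)\leq2^b+rt^{5/4}$. By~\eqref{eqn_P1}, we get $\Delta(H_i)\leq2^t+2^{2rt}\leq2^{b_i}$, which proves (a).

\paragraph{Step 4: describing the hubs.}
It remains to describe the sets $Y_h$ to a decoder who already knows $H$. We choose one witness of each hub as its \emph{root}. By Step 1, after adding short detours, there is a walk of length $O(|Y|)$ which starts from the base of the root, visits all of $[Y_h]$, and uses only edges of $H$ and cliques of hubs created before $h$. We write this walk as a program with three kinds of instructions:
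\begin{itemize}
\item move to a given $H$-neighbour of the current facet;
\item declare a given corner of the current facet to be a witness of $h$;
\item take a given corner of the current facet, which is a witness of an earlier hub $h'$, and move to the base of the $j$-th element of $Y_{h'}$, for a fixed ordering of the corners.
\end{itemize}
Each instruction takes $O(b+\log t)$ bits. By~\eqref{eqn_charge}, the program of $h$ has $O(\mu(X_h)/m)$ instructions. Since the sets $X_h$ are disjoint, there are $O(\mu(\F)/m)$ instructions in total, and at most $r\mu(\F)/m$ hubs. Note that $m\leq t\leq N\leq\mu(\F)$. We describe the set of roots, which by~\eqref{eqn_subset} takes $O(\mu(\F)\log t/m)$ bits, and then list the programs in the order of their roots.

The order in which the hubs were created need not be described. The decoder runs all the programs, and suspends a program at an instruction of the third kind until the corner in question has been declared by a completed program. This is unambiguous because the sets $Y_h$ are disjoint. Each program only waits for earlier hubs, so all the programs are eventually completed.

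By~\eqref{eqn_total}, the description of $H_i$ given $H_{i-1}$ thus takes
\[ O\left(\frac{(b_{i-1}+\log t_i)\,(r+1)^i}{m_{i-1}}\,N\right) \]
bits. For $i\geq2$, the fraction equals $(3rt_{i-1}+A^i)(r+1)^i\,t_{i-1}^{-5/4}$, which is summable in $i$. This proves (c).
\end{proof}

\section{Proof of the main theorems}\label{sec_proof}

\subsection{Halving the set to be located}

We keep $f$ fixed, and assume that the decoder knows the graphs of Proposition~\ref{prop_short}.

\begin{prop}\label{prop_halving}
Let $i\geq1$, and let $k$ be a power of $2$ with $t_i^2\leq k\leq\log N$. For every $S\subset\F$ with $|S|\leq N/k$, there is $S'\subset\F$ with $|S'|\leq N/(2k)$ such that, once $S'$ is located, the set $S$ can be located with $O(i\,r^i\eps_iN)$ further bits.
\end{prop}

\begin{proof}
We drop the index $i$ from $t_i,\eps_i,T_i,\mu_i,H_i$ and $\Psi_i$. We set $\ell=\eps k$ and $\rho=\ell/t$. By~\eqref{eqn_P2}, these are integers satisfying $\rho\geq8$ and $\ell\geq\sqrt k\geq t$. For each corner $u$ based in $S$, let $\Gamma_u=\gamma_u[H^\rho]$.

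\paragraph{Step 1: trapping $\Gamma_u$ takes a large weight.}
We claim that for all $W\subset\F$,
\begin{equation}\label{eqn_heavy}
\Gamma_u\subset\Psi(W)\quad\Longrightarrow\quad\mu(W)>\tfrac17\,\ell\,t^{1/4}.
\end{equation}
If $\Gamma_u=\F$, then $W=\F$, so $\mu(W)\geq N\geq2^k>k^2\geq\ell t^{1/4}$. Otherwise, the next facet in the list of $u$ lies outside $B_H([u],\rho)$ and is $G$-adjacent to $\Gamma_u$. Since $\Gamma_u$ is connected, it then contains facets at each of the $H$-distances $0,1,\dots,\rho$ from $[u]$. We take one at each of the distances $0,7,14,\dots$. This gives more than $\rho/7$ facets whose $H$-balls of radius $3$ are disjoint. By Lemma~\ref{lem_mass}, we obtain $\mu(W)>t^{5/4}\rho/7$, which is~\eqref{eqn_heavy}.

\paragraph{Step 2: facets lying in many windows.}
Let $\kappa=8r(r+1)^ik$. We build a set $\Lambda\subset\F$ greedily, starting from the empty set. A corner $u'$ is \emph{free} if $\gamma_{u'}[\ell]$ does not meet $\Lambda$. As long as some facet $\sigma$ violates the inequality
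\begin{equation}\label{eqn_load}
\mu\big(\{u'\mbox{ free}:\sigma\in\gamma_{u'}[\ell]\}\big)\leq\kappa,
\end{equation}
we add $\sigma$ to $\Lambda$. Each addition lowers the total weight of the free corners by more than $\kappa$. By~\eqref{eqn_total}, we end with $|\Lambda|\leq N/(8k)$, and~\eqref{eqn_load} then holds for all $\sigma$.

\paragraph{Step 3: finding a relay.}
Let $\Pi$ be a random subset of $\F$ which contains each facet independently with probability $1/(8k)$. Let $U$ be the set of facets having a corner $u'$ such that $\gamma_{u'}[\ell]$ does not meet $\Lambda\cup\Pi$. We claim that for every corner $u$ based in $S$,
\begin{equation}\label{eqn_relay}
\P\big(\Gamma_u\subset\Psi(U)\big)\leq\frac1{4r}.
\end{equation}

To prove this, we write $R=r^{i+1}$ and construct deterministic sets $\emptyset=E_0\subset E_1\subset\cdots$ of facets with $|E_s|\leq sR\ell$. Assume that $E_s$ is defined, with $s\leq T$. Let $W_s$ be the set of facets having a free corner $u'$ such that more than half of $\gamma_{u'}[\ell]$ lies in $E_s$. By summing~\eqref{eqn_load} over $\sigma\in E_s$ and using the definition of $T$, we get
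\[ \mu(W_s)\leq\frac{2\kappa|E_s|}{\ell}\leq2\kappa RT=\tfrac17\,\ell\,t^{1/4}. \]
By~\eqref{eqn_heavy} and~\eqref{eqn_escape}, some facet of $\Gamma_u$ has an escape of level $i$ whose last set $\CC$ is disjoint from $W_s$. There are at most $R$ corners based in $\CC$. We obtain $E_{s+1}$ by adding their windows of length $\ell$ to $E_s$.

Let $\mathcal E_s$ be the event that $\gamma_{u'}[\ell]\setminus E_s$ meets $\Pi$ for every free corner $u'$ based in $\CC$. Each of these sets has at least $\ell/2$ elements, so it meets $\Pi$ with probability at least $1-e^{-\eps/16}\geq\eps/32$. Increasing events under a product measure are positively correlated (Harris' inequality~\cite{Har}), so $\P(\mathcal E_s)\geq(\eps/32)^R$.

On $\mathcal E_s$, the set $\CC$ is disjoint from $U$, so $\Gamma_u\not\subset\Psi(U)$ by~\eqref{eqn_escape}. Moreover, $\mathcal E_s$ only depends on $\Pi\cap(E_{s+1}\setminus E_s)$, so the events $\mathcal E_s$ for $0\leq s\leq T$ are independent. The probability that none of them occurs is at most $\exp(-T(\eps/32)^R)$, and~\eqref{eqn_relay} follows from~\eqref{eqn_P2}.

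\paragraph{Step 4: locating $S$.}
We say that $\sigma\in S$ \emph{fails} if $\Gamma_u\subset\Psi(U)$ for one of its corners $u$. Let $S'$ be the union of $\Lambda$, $\Pi$ and the set of failing facets. By~\eqref{eqn_relay}, the expected size of $S'$ is at most
\[ \frac N{8k}+\frac N{8k}+\frac N{4k}=\frac N{2k}, \]
and we fix an outcome with $|S'|\leq N/(2k)$.

For each corner $u$ of a facet of $S$ which does not fail, we choose an escape of level $i$ from a facet of $\Gamma_u$, whose last set is disjoint from $U$. For $0\leq j\leq i$, let $\BB_j$ be the union of the sets $\CC_j$ of these escapes, so that $|\BB_j|\leq RN/k$. Let $H^*=G^\ell\cup H^\rho$. This graph is known to the decoder and satisfies
\[ \Delta(H^*)\leq2^{r\ell}+2^{3rt\rho}\leq2^{4r\ell}. \]
For every corner $u$, the window $\gamma_u[H^*]$ contains $\gamma_u[H^\rho]$, as well as all the windows of $u$ of length at most $\ell$.

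We can therefore apply Lemma~\ref{lem_locate} with the graph $H^*$ and $x=RN/k$. We first locate $\BB_i$ from $S'$, which is possible because $\BB_i$ is disjoint from $U$. We then locate $\BB_{j-1}$ from $\BB_j$ for $j=i,\dots,1$, and finally $S$ from $\BB_0\cup S'$. Since $\log(2+k)=O(\ell)$, each of these $i+2$ rounds takes $O(RN\ell/k)=O(r^i\eps N)$ bits.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm_real}]
The number of realizations is at most $(rN)!$, so we may assume that $N$ is larger than a constant depending on $d$. We fix a realization $f$ and describe it with $O(N)$ bits.

Let $k_0=t_1^2$, and let $L$ be a constant such that $r(1-\frac1{2k_0})^L\leq\frac1{2k_0}$. We select each facet independently with probability $\frac1{2k_0}$, and then add all the facets having a corner whose window of length $L$ contains no selected facet. The resulting set has expected size at most $N/k_0$. Hence there is a set $S_{k_0}$ of size at most $N/k_0$ which meets all the windows of length $L$.

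We now define sets $S_k$ with $|S_k|\leq N/k$, for $k=k_0,2k_0,4k_0,\dots$. As long as $k\leq\log N$, we obtain $S_{2k}$ from $S_k$ by Proposition~\ref{prop_halving}, applied with the index $i$ such that $t_i^2\leq k<t_{i+1}^2$. Each $i$ is used for at most $2A^{i+1}$ values of $k$. The last set $S_{k^*}$ has at most $N/\log N$ elements.

The description of $f$ has four parts.
\begin{enumerate}
\item We describe the graphs $H_i$. By Proposition~\ref{prop_short}, this takes $O(N)$ bits.
\item We list the facets of $S_{k^*}$ and the images of their vertices. This takes $O(\log N)$ bits per facet, so $O(N)$ bits in total.
\item We locate $S_k$ from $S_{2k}$ for $k=k^*/2,\dots,k_0$. Since $A\geq4r$, the number of bits is
\[ O\Big(N\sum_{i\geq1}A^{i+1}\,i\,r^iA^{-2i}\Big)=O(N). \]
\item We locate $\F$ from $S_{k_0}$ by Lemma~\ref{lem_locate} with the graph $G^L$. This takes $O(N)$ bits.
\end{enumerate}
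Once $\F$ is located, the decoder knows $f$. Distinct realizations therefore have distinct descriptions, so there are $2^{O(N)}$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Proposition~\ref{prop_types}, there is a list of $2^{O(N)}$ abstract complexes with $N$ facets such that every triangulation of $P$ of size $N$ is the image of a realization of one of them. By Theorem~\ref{thm_real}, each of these complexes has $2^{O(N)}$ realizations on $P$.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary~\ref{cor_subdiv}]
We fix an ordering of $P$. Given a subdivision with at most $N$ flags, consider its pulling refinement for this ordering (see~\cite[Section 4.3]{DRS}). This is a triangulation of $P$. Each of its $d$-simplices is spanned by the first vertices of the faces of some flag, so its size is at most $N$. The subdivision is determined by this triangulation, together with the set of its $(d-1)$-faces which lie on the boundaries of the cells. By Theorem~\ref{thm_main}, there are $2^{O(N)}$ possibilities.
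\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_lower}]
Let $M=cn\log n$. By Theorem~\ref{thm_main}, there are $2^{O(M)}$ small triangulations of $P$. Each has $O(M)$ edges, so it contains $2^{O(M)}$ matchings. By Theorem~\ref{thm_real}, each also has $2^{O(M)}$ realizations on $Q$. If $c$ is small enough, then in both cases there are at most $n^{n/8}$ favourable outcomes. On the other hand, there are $n^{n/2-o(n)}$ perfect matchings and $n^{n-o(n)}$ bijections, which gives the two bounds.
\end{proof}

\section{Extensions and conjectures}

The proof of Theorem~\ref{thm_real} uses convexity only to see that the chambers are connected, both globally and around each point. It therefore also bounds the number of realizations of a fixed complex as a triangulation of a fixed non-convex polyhedron, provided this polyhedron is a connected manifold with boundary. The constant does not depend on its topology. On the other hand, our constants are enormous even for $d=3$, and it would be interesting to find a practical encoding.

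What the proof really needs is that the region covered by a simplex is determined by a bounded number of points of $P$. This fails if the vertices may be placed anywhere, but we expect a similar bound to hold.

\begin{conj}
Let $P$ be a set of $n$ points inside a $d$-simplex $\Omega$. Consider the triangulations of $\Omega$ of size at most $N$, with arbitrary vertices, such that each point of $P$ lies in the interior of a $d$-simplex. These triangulations induce $2^{O(N+n)}$ different partitions of $P$.
\end{conj}

\end{document}
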